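\documentclass[leqno]{amsart}
\title[Non-vanishing modulo all primes of Rankin--Selberg L-values]{Non-vanishing modulo all primes of central Rankin--Selberg L-values with anticyclotomic twists over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{url}
\usepackage{fullpage}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\Rb}{\bar{R}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bj}{\mathbf{j}}
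\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Lalg}{L^{\mathrm{alg}}}
\newcommand{\sm}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\begin{document}
\subjclass[2020]{11F67, 11G18, 11R23}
\keywords{Non-vanishing; Rankin--Selberg L-values; CM points; Shimura varieties}

\begin{abstract}
Consider a Hilbert cusp form over a totally real field $F$, a Hecke character of a CM extension of $F$, and a prime $\fl\mid\ell$ of $F$. We prove that the greatest common divisor of the central Rankin--Selberg L-values, twisted by a packet of anticyclotomic characters of conductor $\fl^n$, stabilizes as $n$ grows, at all primes $p\neq\ell$ at once. There is no condition on the level, on the splitting of $p$, or on the relative size of the weights. When $\fl$ has degree one, it follows that almost all normalized twisted values are prime to any given $p\ne\ell$, and that the primes dividing some non-zero value have density zero.
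\end{abstract}
\maketitle

\section{Introduction}

Washington's theorem \cite{Was} on Dirichlet L-values modulo $p$ with twists of $\ell$-power conductor is the model for a number of non-vanishing theorems that enter the proofs of Main Conjectures. For the Rankin--Selberg product of a Hilbert cusp form and a Hecke character of a CM field there are two methods, and the weights decide which one applies. If the character has the smaller weight at every archimedean place, the central value is a sum over a definite Shimura set. Vatsal \cite{Va} and Cornut--Vatsal \cite{CV05,CV07} studied such sums with Ratner's theorem, and there are results modulo $p$ over totally real fields by Hung \cite{Hu} and Burungale--He--Tian--Ye \cite{BHTY}. If the character has the larger weight at every place, the central value is a sum over CM points of a Hilbert modular variety. Brako\v cevi\'c \cite{Br}, over $\Q$ and extending the thesis of Sun, and Hsieh \cite{Hs} treated this case for $p$ split in the CM field, using Hida's theorem \cite{Hi04} on Zariski density of CM points modulo $p$.

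The second group of results is incomplete. Venkatesh found a gap in the proof of the density theorem. Hida \cite{Hi} repaired it under an additional hypothesis on the set of CM points, and he records non-vanishing for \emph{all but finitely many} twists as an open question. For self-dual Hecke L-values it has since been obtained by a passage to a definite Shimura set \cite{BHKO,BHTY}. We know of no result of this kind when the character has the larger weight at some places and the smaller weight at others.

The purpose of this paper is to prove one theorem that covers every configuration of weights, every level and every prime $p\neq\ell$, and that is moreover uniform in $p$. The main ingredient replaces Zariski density in a fixed characteristic by equidistribution on a Shimura variety over $\Z[1/\ell]$, taken with its constructible topology.

We now state the results. Let $M$ be a totally imaginary quadratic extension of a totally real field $F$, with quadratic character $\eta$. Let $\pi$ be the unitary cuspidal representation of $\GL_2(\A_F)$ generated by a Hilbert newform whose weights $k_\tau\geq1$ have the same parity, and let $\omega$ be its central character, which is of finite order. Let $\lambda$ be any Hecke character of $M$ with $\lambda|_{\A_F^\times}=\omega^{-1}$. Fix a prime $\fl\mid\ell$ of $F$, and let $\Gamma\cong\Z_\ell^{[F_\fl:\Q_\ell]}$ be the maximal torsion-free quotient of the anticyclotomic class group of conductor $\fl^\infty$. The letter $\chi$ always denotes a finite order character of $\Gamma$. Write $\pi_M$ for the base change of $\pi$. The sign of the functional equation of $L(s,\pi_M\otimes\lambda\chi)$ is the same for all $\chi$ of large conductor. We assume throughout that
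\begin{equation}\label{hyp}
\text{this sign is $+1$, and $\pi\not\cong\pi\otimes\eta$.}
\end{equation}
The other anticyclotomic characters of $\fl$-power conductor are reached by changing $\lambda$.

In Section \ref{sec:char} we attach to each $\chi$ of large conductor $\fl^n$ a sign $\epsilon(\chi)$. It is $+$ if $\fl$ splits in $M$, and $(-1)^n$ if $\fl$ is inert. For $1\le s<n$, an \emph{$s$-packet of conductor $\fl^n$} is the set of products of one character of conductor $\fl^n$ with all characters of conductor dividing $\fl^{n-s}$. Let $\Rb=\bar\Z[1/\ell]$, where $\bar\Z\subset\C$ is the ring of algebraic integers.

\begin{theorem}\label{main}
There are an integer $n_0$ and periods $\Omega_+,\Omega_-\in\C^\times$ with algebraic ratio such that
\[\Lalg(\chi):=\frac{L(\frac12,\pi_M\otimes\lambda\chi)}{\Omega_{\epsilon(\chi)}}\]
lies in $\Rb$ for every $\chi$ of conductor $\fl^n$ with $n\geq n_0$, and such that the following holds. For each $s\geq1$ and all sufficiently large $n$, the values $\Lalg(\chi)$ on any $s$-packet of conductor $\fl^n$ generate the unit ideal of $\Rb$.
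\end{theorem}

In degree one this becomes a statement about individual values. For a prime $p\neq\ell$ put $e(p)=\ord_\ell(p^{2(\ell-1)}-1)$. An element of $\Rb$ is \emph{prime to $p$} if it lies in no prime ideal above $p$.

\begin{theorem}\label{degone}
Suppose that $F_\fl=\Q_\ell$. For each $r$ there is an integer $n(r)$ such that, for every $\chi$ of conductor $\fl^n$ with $n\geq n(r)$, the value $\Lalg(\chi)$ is prime to every $p\neq\ell$ with $e(p)\leq r$. In particular:
\begin{itemize}
\item[(1)] for each $p\neq\ell$, the value $\Lalg(\chi)$ is prime to $p$ for all but finitely many $\chi$;
\item[(2)] for $p$ in a set of density one, every non-zero $\Lalg(\chi)$ with $n\geq n_0$ is prime to $p$.
\end{itemize}
\end{theorem}

Any other period that makes these L-values algebraic, such as the power of a CM period in \cite{Br,Hs}, differs from $\Omega_\pm$ by a fixed algebraic number. For such a period, then, (2) holds as stated and (1) holds for all but finitely many $p$, split or not. At each of the remaining primes other than $\ell$, the valuation of the L-value eventually depends on $\epsilon(\chi)$ alone.

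We do not compute these finitely many stable valuations, and our bounds on $n$ are ineffective. When $F_\fl\neq\Q_\ell$ we obtain, for each prime of $\Rb$, a good character in every packet, and we do not obtain all but finitely many characters. The second condition in (\ref{hyp}) is used only in Lemma \ref{ideal}. Without it, for each sign $\epsilon$, either all the L-values with $n\ge n_0$ and $\epsilon(\chi)=\epsilon$ vanish, or the theorems hold for them.

The reduction of the problem to a sum of boundedly many CM values goes back to Washington, Sinnott \cite{Si} and Hida. To treat that sum we observe that a scheme of finite type over $\Z$ has only countably many points, and is compact in the constructible topology. Reductions of CM points modulo varying primes therefore have limit measures, and these live on countably many homogeneous spaces. We show that the limits are invariant under a product of groups $\mathrm{SL}_2(F_\fl)$. In the supersingular and definite cases we use Ratner's theorem, as in \cite{Va,CV05}. In the other cases we use $\ell$-adic monodromy and the Tate conjecture for abelian varieties, tools brought to Hecke-stable subvarieties by Chai \cite{Ch} and Hida \cite{Hi10}, together with the linearization argument of Dani--Margulis \cite{DM}. Assertion (2) is an analogue of a theorem of Horie \cite{Ho} on cyclotomic class numbers.

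\tableofcontents

\section{Anticyclotomic characters and modular forms}

\subsection{Anticyclotomic characters}\label{sec:char}
For a place $v\neq\fl$ of $F$, let $T_v=\cO_{M,v}^\times$ if $v$ splits in $M$, and $T_v=M_v^\times$ otherwise. Put
\[\cG=\A_M^\times\Big/M^\times\A_F^\times\prod_{v\neq\fl}T_v .\]
Let $\cO$ be the ring of integers of $F_\fl$, with uniformizer $\varpi$ and residue field of order $q$. The map $\cO_{M,\fl}^\times/\cO^\times\to\cG$ has finite kernel and cokernel. So the torsion subgroup $\Delta$ of $\cG$ is finite, and $\Gamma=\cG/\Delta$.

\begin{lemma}\label{torsion}
If an idele $\delta$ represents a non-trivial element of $\Delta$, then $\delta_\fl\notin M^\times F_\fl^\times$.
\end{lemma}
\begin{proof}
Otherwise we may assume $\delta_\fl=1$. Some power $\delta^a$ lies in $\alpha\A_F^\times\prod T_v$ with $\alpha\in M^\times$, and the $\fl$-component shows that $\alpha\in F^\times$. For $v\neq\fl$ the group $M_v^\times/F_v^\times T_v$ is torsion-free. Hence $\delta_v\in F_v^\times T_v$ for all such $v$, and the class of $\delta$ is trivial.
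\end{proof}

Write $\cO_{M,\fl}=\cO[\theta]$ with $\theta^2=\theta_1\theta-\theta_2$, and put $t(b)=1+b\theta$. Fix an additive character $\psi$ of $F_\fl$ of conductor $\cO$. The conductor of $\chi$ is $\fl^n$ ($n\geq2$) if $\chi$ is trivial on $t(\fl^n)$ and not on $t(\fl^{n-1})$. There is then a unit $u_\chi$, determined modulo $\fl^{\lfloor n/2\rfloor}$, such that
\begin{equation}\label{uchi}
\chi(t(b))=\psi(-u_\chi b/\varpi^n)\qquad(b\in\fl^{\lceil n/2\rceil}).
\end{equation}
Fix $s_0\geq1$ such that $1+\fl^{s_0}$ consists of norms from $M_\fl$. For $n\geq2s_0$ we set $\epsilon(\chi)=\eta_\fl(\varpi^nu_\chi)$. For $n$ large compared with $s$, the $s$-packets are the sets
\[X(n,s,u)=\{\chi\text{ of conductor }\fl^n:\ u_\chi\equiv u \bmod \fl^s\},\qquad u\in(\cO/\fl^s)^\times .\]

\subsection{Test vectors}
By the first condition in (\ref{hyp}) and the theorem of Tunnell and Saito (see \cite[Theorem 1.3]{YZZ}), there is a quaternion algebra $B\supset M$ over $F$, split at $\fl$, such that $\pi$ transfers to a representation $\pi^B$ of $B_\A^\times$ with $\Hom_{M_v^\times}(\pi_v^B,\lambda_v^{-1})\neq0$ for all $v\neq\fl$. Let $\nu$ be the reduced norm, and write $B=M\oplus\bj M$ with $\bj t=\bar t\,\bj$ for $t\in M$. Let $\Sigma$ be the set of real places where $B$ splits. If $\lambda_\tau(z)=(z/|z|)^{d_\tau}$, then $\Sigma=\{\tau:|d_\tau|\geq k_\tau\}$.

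For $v\neq\fl$ we choose $\varphi_v\in\pi^B_v$ as follows.
\begin{itemize}
\item If $v$ is not split, $\varphi_v$ spans the line on which $M_v^\times$ acts by $\lambda_v^{-1}$.
\item If $v$ is split, identify $M_v$ with the diagonal matrices of $B_v=\Mat_2(F_v)$, compatibly with the order $\cO_M+\bj\cO_M$ for almost all $v$, and put $\lambda_{v,1}(y)=\lambda_v(y,1)$. Then $\varphi_v$ is the new vector of $\pi_v\otimes\lambda_{v,1}$, regarded as a vector of $\pi_v$.
\end{itemize}
In both cases $T_v$ acts on $\varphi_v$ by $\lambda_v^{-1}$.

Identify $B_\fl$ with $\Mat_2(F_\fl)$ so that $\theta=\sm01{-\theta_2}{\theta_1}$. We use the notation
\[H=\mathrm{SL}_2(F_\fl),\quad \bn(b)=\sm1b01,\quad\bar\bn(b)=\sm10b1,\quad g_n=\diag(\varpi^n,1),\quad a_m=\diag(\varpi^m,\varpi^{-m}),\]
and $N=\bn(F_\fl)$, $\bar N=\bar\bn(F_\fl)$. Realize $\pi_\fl$ in its Kirillov model for $\psi$, and let $\mathcal K$ be the subspace of functions with algebraic values. It is a $\Qb$-structure of $\pi_\fl$, and it contains the characteristic functions
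\[w_0=\mathbf 1_{\cO^\times},\qquad w_{u,s}=\mathbf 1_{u+\fl^s}.\]
For $w\in\mathcal K$ let $\varphi_w=w\otimes\bigotimes_{v\neq\fl}\varphi_v$.

\subsection{Values at CM points}
The vector $\varphi_\infty$ is obtained from a holomorphic vector by Maass--Shimura operators, and is an eigenvector of $M_\infty^\times$. The theorem of Shimura and Harris on CM values of such derivatives of arithmetic forms (\cite{Sh}, \cite{Ha}) therefore gives the following.

\begin{fact}\label{shimura}
There is $\Omega_0\in\C^\times$ such that $\varphi_w(b)\in\Omega_0\Qb$ for all $w\in\mathcal K$ and all finite ideles $b$ of $B$.
\end{fact}

For $t\in\A_M^\times$ and $g\in\GL_2(F_\fl)$ put
\[\phi_w(t,g)=\lambda(t)\varphi_w(tg)/\Omega_0 .\]
This number is algebraic, and depends only on the class of $t$ in $\cG$. We have
\begin{equation}\label{move}
\phi_w(t,t'g)=\lambda(t')^{-1}\phi_w(tt',g)\quad\text{and}\quad\lambda(t')\in\Rb^\times\qquad(t'\in M_\fl^\times).
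\end{equation}
The last assertion holds because a power of $\lambda(t')$ is a product of conjugates of $\ell$-units of $M$.

\section{Shimura varieties}

\subsection{Abelian varieties with complex multiplication}
Regard $V=B$ as a right $M$-space, with the Hermitian form whose quadratic form is $\nu$. Its group of similitudes is $(B^\times\times M^\times)/F^\times$, acting by $(b,z)x=bxz^{-1}$. Let $G_{/\Q}$ be the subgroup of similitudes with rational multiplier, and let $\mathbf T\subset G$ be the torus preserving the lines $M$ and $\bj M$. We embed $H$ in $G(\Q_\ell)$ by $g\mapsto(g,1)$. Then $V_\fl\cong M_\fl^2$, with $H$ acting in the standard way. An idele $t$ of $M$ gives the element $\underline t=(t,t)$ of $\mathbf T(\A)$, which acts on the two lines by $1$ and $\bar t/t$.

Give the two lines CM types that differ exactly above $\Sigma$. This defines a special point $h_0$ of a Shimura datum of PEL type for $G$, with signature $(1,1)$ at $\Sigma$ and definite elsewhere. The choice of the first CM type at $\tau\in\Sigma$ is a choice of orientation. We make it so that $\varphi_\tau$ lies in the holomorphic half of $\pi_\tau$. Let $A_0$ be the abelian variety at $h_0$. It is isogenous to a product of two abelian varieties with complex multiplication by $M$, and $H_1(A_0,\Q)=V$.

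For an abelian variety $A$ with $M$-action over an algebraically closed field, $\End_M^0(A)$ denotes the algebra of $M$-linear elements of $\End(A)\otimes\Q$. If $A$ is $A_0$ or its reduction at a prime of $\Rb$, then $\End^0_M(A)\otimes_MM_\fl$ embeds in $\End_{M_\fl}(V_\fl)=\Mat_2(M_\fl)$. In particular $\dim_M\End^0_M(A)\leq4$.

\begin{lemma}\label{rational}
For such $A$, if $\underline t_\fl$ is a scalar multiple of an element of $\End_M^0(A)$, then $t_\fl\in M^\times F_\fl^\times$.
\end{lemma}
\begin{proof}
That element preserves both CM factors, so it lies in $M\times M$. Hence $\bar t_\fl/t_\fl$ is an element of $M$ of norm one, and Hilbert's Theorem 90 applies.
\end{proof}

\subsection{Integral models}
Choose an $\cO_M$-lattice $\Lambda\subset V$ on which the polarization is integral. Choose a compact open subgroup $U^{(\ell)}\subset G(\A^{(\ell\infty)})$, and a compact subgroup $C\subset G(\Q_\ell)$ centralizing $H$, with $H\cap C=1$ and $HC$ open. We take them small enough to preserve $\Lambda$, to be torsion-free at $\ell$, and to fix all the functions $(b,z)\mapsto\varphi_w(b)\lambda(z)$. The group $C$ acts on $V_\fl$ by scalars. The letter $U$ always denotes a sufficiently small compact open subgroup of $H$.

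Let $E$ be a number field, which we enlarge when necessary, and let $R=\cO_E[1/\ell]$. Let $S_U$ be the Shimura variety of level $U^{(\ell)}CU$ over $E$, with its abelian scheme $A$. Let $P_U\to S_U$ be the scheme of \emph{frames}: $M$-linear similitudes $V\otimes\cO_{S_U}\cong H_1^{\mathrm{dR}}(A)$ carrying the filtration of $h_0$ to the Hodge filtration. The group $H$ acts on the right on $S=\varprojlim_US_U$ and on $P=\varprojlim_UP_U$.

Fix an $(M\times M)$-linear frame $f_0$ of $A_0$ defined over $E$. For a finite idele $t$ of $M$, let $x_t\in P(\Qb)$ be the point $[h_0,\underline t]$ with the frame $f_0$.

\begin{proposition}\label{model}
Let finitely many finite ideles $t$ be given. For $E$ large enough, $P\to S$ has an $H$-equivariant model $\cP\to\cS$ over $R$ with the following properties.
\begin{itemize}
\item[(1)] $\cP$ and $\cS$ are pro-\'etale $U$-torsors over models $\cP_U$ and $\cS_U$, which are flat and of finite type over $R$. The polarized abelian scheme $A$ extends to $\cS_U$ with its $\cO_M$-action.
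\item[(2)] There is a character $\varepsilon:\pi_1(\mathrm{Spec}\,R)\to M_\fl^\times$ such that, if a point of $\cS_U$ over a field has monodromy $\rho$ with values in $U$, then the Galois action on $V_\fl A$ is $\rho\otimes\varepsilon$.
\item[(3)] The given $x_t$ extend to points of $\cP(\Rb)$. There is a character $\rho_0:\Gal(\Qb/E)\to U\cap M_\fl^\times$ such that $\sigma x_t=x_t\rho_0(\sigma)$ for every finite idele $t$.
\end{itemize}
\end{proposition}
\begin{proof}
Define $\cS_U$ as the normalization in $S_U$ of the Siegel moduli scheme over $R$ with $\ell$-power level. The $\ell$-power tower of the Siegel scheme is \'etale and carries the Hecke action at $\ell$. Normalization commutes with \'etale base change, so $\cS$ inherits both properties. Endomorphisms of abelian schemes extend over a normal base.

Fix an integer $c\geq1$. The map $f\mapsto(cf,cf^{-1})$ embeds $P_U$ in the generic fibre of the vector bundle $\underline{\Hom}(\Lambda,H_1^{\mathrm{dR}})\oplus\underline{\Hom}(H_1^{\mathrm{dR}},\Lambda\otimes\cO_{\cS_U})$ over $\cS_U$. Let $\cP_U$ be the Zariski closure. Isogenies of $\ell$-power degree induce isomorphisms on $H_1^{\mathrm{dR}}$, so $H$ acts on $\cP$. This proves (1).

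The Galois action on $V_\fl A$ is $\rho$ times the scalar character coming from $C$, and the square of that character is $\det_{M_\fl}V_\fl A$. This local system comes from $G/G^{\mathrm{der}}$. By the reciprocity law for connected components, for large $E$ it is the pull-back to $S_U$ of the character $\det_{M_\fl}V_\fl A_0$ of $\Gal(\Qb/E)$. For large $E$ the variety $A_0$ has good reduction everywhere, and the identity extends to the normal scheme $\cS_U$. The image of $C$ is small, so we may take square roots. This proves (2).

The given $x_t$ are integral for a suitable $c$. The Galois action on the Tate module of $A_0$ is a character with values in $\mathbf T(\A^{(\infty)})$. For large $E$ it takes values in $U^{(\ell)}CU$, and we let $\rho_0$ be its $U$-component. It commutes with every $\underline t$, which gives (3).
\end{proof}

These properties persist when $E$ is enlarged and the models are base changed.

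\subsection{Modular forms as functions of frames}

\begin{proposition}\label{function}
There is an $H$-equivariant $\Qb$-linear map $w\mapsto\Phi_w$ from $\mathcal K$ to the regular functions on $P_{\Qb}$ such that $\Phi_w(x_tg)=\phi_w(t,g)$ for all finite ideles $t$ and all $g\in H$.
\end{proposition}
\begin{proof}
Restrict $\varphi_w(b)\lambda(z)$ to $G(\A)$, and multiply it by the power of the absolute value of the multiplier that makes its $\mathbf T(\mathbb R)$-character algebraic. The result is a nearly holomorphic cusp form with value $\lambda(t)\varphi_w(tg)$ at $\underline tg$. A nearly holomorphic form is an algebraic section of the automorphic vector bundle attached to a representation of the Hodge parabolic subgroup. So it defines a regular function on $P_\C$ (\cite{Ha}, \cite[Chapter III]{Mi}). The frame $f_0$ differs from the Betti frame by a fixed element of $\mathbf T(\C)$, which acts on this function by a scalar independent of $w$. After rescaling we obtain functions on $P_\C$ with the required values. These values are algebraic by Fact \ref{shimura}. They are therefore unchanged if we apply a $\Qb$-linear projection $\C\to\Qb$ to $\cO(P_\C)=\cO(P_{\Qb})\otimes\C$.
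\end{proof}

\section{An explicit Waldspurger formula}

For $\chi$ of conductor $\fl^n$ put
\[Q(\chi)=|\Delta|\int_{\cG}\phi_{w_0}(t,g_n)\chi(t)\,dt,\]
where $dt$ has total mass one.

\begin{proposition}\label{wald}
There is a constant $c_0\in\C^\times$ such that, for all $\chi$ of sufficiently large conductor $\fl^n$,
\[Q(\chi)^2=c_0\,\zeta_\chi\,q^{-n}L(\tfrac12,\pi_M\otimes\lambda\chi)\]
with a root of unity $\zeta_\chi$.
\end{proposition}
\begin{proof}
We write $\doteq$ for equality up to a root of unity and a non-zero constant independent of $\chi$ and $n$. Put $\xi=\lambda\chi$, and let $\mathrm{Per}(\varphi)=\int\varphi(t)\xi(t)\,dt$, the integral being over $M^\times\A_F^\times\backslash\A_M^\times$. For pure tensors $\varphi,\varphi^*\in\pi^B$, Waldspurger's formula (\cite{Wal}, \cite[Theorem 1.4]{YZZ}) reads
\[\mathrm{Per}(\varphi)\overline{\mathrm{Per}(\varphi^*)}\doteq L(\tfrac12,\pi_M\otimes\xi)\prod_v\frac{c_vI_v}{L(\frac12,\pi_{M,v}\otimes\xi_v)},\qquad I_v=\int_{M_v^\times/F_v^\times}\langle t\varphi_v,\varphi_v^*\rangle\,\xi_v(t)\,dt .\]
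Here the $c_v$ do not depend on $\xi$, and the factor at $v$ is $1$ when all data are unramified.

Take $\varphi=g_n\varphi_{w_0}$ and $\varphi^*(b)=\overline{\varphi(b\bj)}\,\omega(\nu(b))$. Then $\varphi^*\in\pi^B$, and $\xi(t)\varphi^*(t)=\overline{\xi(\bar t)\varphi(\bar t)}$. So the left side is $\mathrm{Per}(\varphi)^2\doteq Q(\chi)^2$. Where $B_v$ is split we have $\varphi_v^*\doteq\bj\varphi_v'$, where $W'(y)=\overline{W(-y)}\omega_v(y)$ in the Kirillov model; this operation satisfies $(gW)'=\omega_v(\det g)^{-1}gW'$.

\emph{Non-split $v\neq\fl$.} Both $\varphi_v$ and $\varphi_v^*$ are $\lambda_v^{-1}$-eigenvectors, and $\chi_v=1$. The factor is a non-zero constant.

\emph{Split $v\neq\fl$.} Put $\xi_1(y)=\xi_v(y,1)$ and $Z(W)=\int W(y)\xi_1(y)d^\times y$. Then $I_v\doteq Z(\varphi_v)\overline{Z(\varphi_v^*)}$. As $\chi_v$ is unramified, $Z(\varphi_v)\doteq L(\frac12,\pi_v\otimes\xi_1)$. The local functional equation gives $\overline{Z(\varphi_v^*)}\doteq\epsilon(\frac12,\pi_v\otimes\xi_1)L(\frac12,\tilde\pi_v\otimes\xi_1^{-1})$, and the $\epsilon$-factor is $\doteq1$. So the factor at $v$ is $\doteq1$.

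\emph{The place $\fl$.} For large $n$ the local L-factor is $1$. We have $\bj=t_0\sm10{\theta_1}{-1}$ with $t_0\in M_\fl^\times$, so $\varphi_\fl^*\doteq t_0g_nw_0'$ for large $n$. Thus
\[I_\fl\doteq\int_{M_\fl^\times/F_\fl^\times}\langle g_n^{-1}tg_nw_0,w_0'\rangle\,\lambda\chi(t)\,dt .\]
Let $w_0$ and $w_0'$ be fixed by the principal congruence subgroup of level $\fl^c$. For $t=\alpha+\beta\theta$,
\begin{equation}\label{conj}
g_n^{-1}tg_n=\begin{pmatrix}\alpha&\beta\varpi^{-n}\\-\beta\theta_2\varpi^n&\alpha+\beta\theta_1\end{pmatrix}.
\end{equation}
Suppose first that $t\notin F_\fl^\times t(\fl^{n-c})$. Normalize so that $\min(\ord\,\alpha,\ord\,\beta)=0$; then $\ord\,\beta\leq n-c-1$. The matrix (\ref{conj}) lies in
\[\bar\bn(\fl^c)\begin{pmatrix}0&\beta\varpi^{-n}\\-\nu(t)\varpi^n/\beta&0\end{pmatrix}\bar\bn(\fl^c).\]
Multiplication of $t$ by an element of $t(\fl^{n-1})$ multiplies $\beta$ and $\nu(t)$ by elements of $1+\fl^c$. For large $n$ it therefore changes neither the matrix coefficient nor $\lambda(t)$. Since $\chi$ is non-trivial on $t(\fl^{n-1})$, these $t$ contribute zero.

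For $b\in\fl^{n-s}$ and $n\geq2s+c$, formula (\ref{conj}) shows that
\begin{equation}\label{unip}
g_n^{-1}t(b)g_nw_0=\bn(b/\varpi^n)w_0 .
\end{equation}
We take $s=c$ and use (\ref{uchi}) to find
\[I_\fl\doteq q^{-n}\int_{\fl^{-c}}\langle\bn(a)w_0,w_0'\rangle\,\psi(-u_\chi a)\,da\doteq q^{-n}\langle w_{u_\chi,c},w_0'\rangle\doteq q^{-n}.\qedhere\]
\end{proof}

\section{Equidistribution of CM points modulo varying primes}

Fix finite ideles $t_1,\dots,t_h$ of $M$ whose $\fl$-components are \emph{distinct modulo $M^\times F_\fl^\times$}. Put $x_i=x_{t_i}$. Fix $U$, and a model as in Proposition \ref{model} in which the $x_i$ are integral.

\subsection{Limit measures}
Let $m$ run through an infinite set of positive integers, and let $\fP_m$ be non-zero primes of $\Rb$, with residue fields $\kappa_m$. We consider two situations.
\begin{itemize}
\item[(A)] The characteristic of $\kappa_m$ tends to infinity. We put $\cY=\cP$ and $\kappa=\Qb$.
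\item[(B)] The prime $\fP_m$ is constant, above a prime $\fp$ of $R$, and an integer $e\geq1$ is given. We put $\kappa=\kappa_m$, and let $\cY$ be the Greenberg transform \cite{Gr} of $\cP\otimes R/\fp^e$.
\end{itemize}
In (B), the scheme $\cY_U$ is of finite type over $R/\fp$. Its $\kappa$-points are the points of $\cP_U$ with values in $R_\fp^{\mathrm{ur}}/\fp^e$, and it maps to the special fibre of $\cP_U$. The Greenberg transform commutes with products and takes \'etale covers to their pull-backs. So in both situations $\cY\to\cY_U$ is a pro-\'etale $U$-torsor, $H$ acts on $\cY$, and there is an equivariant map $\cY\to\cS$. The points $x_i$ reduce to a point $y_m\in\cY^h(\kappa_m)$. In (B) this uses the fact that the $x_i$ are unramified at $\fp$, the tower being \'etale.

Let $|\cY^h|$ be the set of points of the scheme $\cY^h$, with the constructible topology. It is a compact metrizable space on which $H^h$ acts continuously, and its open and closed subsets are the constructible ones. The $U^h$-orbits are the fibres over the points of $\cY_U^h$, so \emph{there are only countably many}. We let $H$ act diagonally, and define $\mu_m$ as the image of the Haar probability measure of $U$ under
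\[U\to|\cY^h|,\qquad k\mapsto y_mka_m .\]
After passing to a subsequence, the $\mu_m$ converge to a probability measure $\mu$. This means that $\mu_m(Z)\to\mu(Z)$ for every constructible $Z$.

Put $\cE=\End_M^0(A_0\otimes\kappa)$. We assume that $E$ is so large that the elements of $\cE$ are defined over $E$ in (A), and over $R/\fp$ in (B).

\begin{theorem}\label{equi}
The measure $\mu$ is invariant under $H^h$.
\end{theorem}

For fixed $b$ and large $m$ we have $Ua_m\bn(b)=U\bn(\varpi^{2m}b)a_m=Ua_m$. Hence $\mu$ is invariant under the diagonal action of $N$. The rest of the proof depends on the dimension of $\cE$.

\subsection{The case $\dim_M\cE=4$}
We use the following consequence of Ratner's theorems \cite{Ra}; see \cite[\S2]{CV05} and \cite{Sha}.

\begin{fact}\label{ratner}
Let $\Gamma_1,\dots,\Gamma_h$ be cocompact lattices in $H$. Suppose that, for $i\neq j$, no $\bar N$-conjugate of $\Gamma_i$ is commensurable with $\Gamma_j$. Then the points $(\Gamma_i\bar\bn(b))_i$ with $b\in\fl^{-m}$ become uniformly distributed in $\prod_i\Gamma_i\backslash H$ as $m\to\infty$.
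\end{fact}

The same is then true for $b\in\varpi^{-m}(1+\fl^c)$ with $c$ fixed. Indeed, any limit measure is $\bar N$-invariant and bounded by a multiple of the Haar measure, which is ergodic.

If $\Sigma\neq\emptyset$, no member of our family in characteristic zero has $\dim_M\End_M^0=4$, because $M$ has a one-dimensional eigenspace in its Lie algebra. So in (A) we have $\Sigma=\emptyset$, and $S_U$ is finite. Let $k_0$ be $E$ in (A), and $R/\fp$ in (B). In both situations $\cS_U(k_0)$ is finite.

The Galois group of $k_0$ commutes with $\cE$, so its image under $\rho_0$ is central in $U$, hence trivial. The image $\bar x_i$ of $x_i$ in $\cS(\kappa)$ is therefore rational over $k_0$, as are its $H$-translates. Its stabilizer $\Gamma_i\subset H$ meets $U$ trivially, and $\Gamma_i\backslash H/U$ is finite. So $\Gamma_i$ is a cocompact lattice, and the $H^h$-orbit of $\bar x=(\bar x_i)$ in $|\cS^h|$ is $X=\prod_i\Gamma_i\backslash H$.

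The $\Gamma_i$ are pairwise non-commensurable. To see this, put $\cE_i=\underline t_i^{-1}\cE\,\underline t_i$, an $M$-form of $\Mat_2(M_\fl)$. Each $\gamma\in\Gamma_i$ is a scalar multiple of some $\alpha\in\cE_i^\times$, so $\gamma^2=\alpha^2/\det\alpha\in\cE_i$. If $\Gamma_i\cap\Gamma_j$ is a lattice, it is Zariski dense, and the squares of its elements span $\Mat_2(M_\fl)$. Then $\cE_i=\cE_j$. By the Skolem--Noether theorem, $\underline t_j\underline t_i^{-1}$ is a scalar multiple of an element of $\cE$, and Lemma \ref{rational} gives $i=j$.

For $i\neq j$, the $g\in H$ that conjugate $\Gamma_i$ to a lattice commensurable with $\Gamma_j$ form a countable set, which does not contain $1$. A non-trivial unipotent element lies in just one conjugate of $\bar N$. So for almost every $k\in U$ the lattices $k^{-1}\Gamma_ik$ satisfy the hypothesis of Fact \ref{ratner}.

Put $\mathbf w=\sm0{-1}10$, so that $\bar\bn(b)=\bn(1/b)\,\diag(1/b,b)\,\mathbf w\,\bn(1/b)$. Let $f$ be a locally constant function on $X$. For $c$ and $m$ large and $b\in\varpi^{-m}(1+\fl^c)$ this identity gives
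\[\int_Uf(\bar xka_m)\,dk=\int_Uf(\bar xk\,\bar\bn(b)\mathbf w^{-1})\,dk .\]
Averaging over $b$, we see that the left side tends to the Haar integral of $f$. Thus the image of $\mu$ in $|\cS^h|$ is the Haar measure of $X$. In (A) we have also used that the reductions modulo $\fP_m$ of an $R$-point of $\cS_U^h$ converge to its generic point.

Now $\mu$ is carried by countably many $H^h$-orbits lying over $X$. Each is a covering space $\Gamma'\backslash H^h$ of $X$ with countable fibres. So the restriction of $\mu$ to it is absolutely continuous with respect to Haar measure. The square root of its density is an $N$-invariant vector in $L^2(\Gamma'\backslash H^h)$. By Mautner's lemma this vector is fixed by the diagonal $H$. It is then fixed by the groups $N^h$ and $\bar N^h$, which are contracted by $a_1^{\pm1}$, and so by $H^h$. This proves Theorem \ref{equi} in the present case.

\subsection{The case $\dim_M\cE<4$}
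In (A) we now have $\Sigma\neq\emptyset$, since otherwise the two CM factors of $A_0$ would be isogenous. We use the theorems of Tate, Zarhin, Mori and Faltings (\cite{MB}, \cite{FW}) in the following form.

\begin{fact}\label{tate}
Let $A$ and $A'$ be abelian varieties with $M$-action over a finitely generated field of characteristic different from $\ell$. Then $V_\fl A$ is a semisimple Galois module, and $\Hom_M^0(A,A')\otimes_FF_\fl$ is the space of $M_\fl$-linear Galois maps $V_\fl A\to V_\fl A'$.
\end{fact}

We also use the fact that, for two polarized abelian schemes, the homomorphisms $\alpha$ with $\mathrm{Tr}(\alpha^\dagger\alpha)$ bounded are parametrized by a scheme that is finite over the base.

Let $z\in|\cY^h|$, with image $z_U\in\cY_U^h$. The residue field of $z_U$ is finitely generated. Over it we have abelian varieties $A_1,\dots,A_h$, and a monodromy representation $(\rho_1,\dots,\rho_h)$ whose image is the stabilizer of $z$ in $U^h$. Let $\fs(z)\subset\mathfrak{sl}_2(F_\fl)^h$ be the $\Q_\ell$-Lie algebra of the stabilizer, and let $\fs'(z)$ be its $F_\fl$-span. We show in four steps that $\mu$-almost every $z$ is fixed by $H^h$.

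\medskip
\emph{Step 1. For almost every $z$, the group $N$ normalizes $\fs(z)$.}
The map $z\mapsto\fs(z)$ to the Grassmannians of $\mathfrak{sl}_2(F_\fl)^h$ over $\Q_\ell$ is equivariant. It is Borel, being continuous on each $U^h$-orbit. So the image of $\mu$ is $N$-invariant. Fix $b\in F_\fl$. For any subspace $\fs$, the translate of $\fs$ by $\bn(ab)$ is given by polynomials in $a\in\Q_\ell$. As $|a|\to\infty$ it tends to a limit, which is fixed by $\bn(\Q_\ell b)$. By dominated convergence, an invariant probability measure is carried by these fixed points. Now let $b$ run through a basis of $F_\fl$ over $\Q_\ell$.

\medskip
\emph{Step 2. For almost every $z$, each projection of $\fs'(z)$ is $\mathfrak{sl}_2(F_\fl)$.}
A subalgebra normalized by $N$ is $0$, $\mathrm{Lie}\,N$, the Borel subalgebra $\mathfrak b$, or $\mathfrak{sl}_2$. The middle two are excluded by semisimplicity. If the $i$-th projection is $0$, then Fact \ref{tate} gives $\dim_M\End_M^0(A_i)=4$ over an algebraic closure.

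In (A) each fibre over a prime of $R$ has $\mu$-measure zero. So almost every $z$ has characteristic zero, where $\dim_M\End_M^0(A_i)=4$ is impossible. In (B) we may suppose that $z_U$ has positive mass. Its closure then has positive mass for some $\mu_m$, and so contains the image of a point $y_mka_m$. Specializing endomorphisms gives $\dim_M\cE=4$, a contradiction.

In particular, for almost every $z$ we have $\End_M^0(A_i)=M$ geometrically, for all $i$.

\medskip
\emph{Step 3. For almost every $z$ we have $\fs'(z)=\mathfrak{sl}_2(F_\fl)^h$.}
Suppose this fails for some $z$ as in Step 2 with $z_U$ of positive mass. By Goursat's lemma, the projection of $\fs'(z)$ to some pair of factors $i\neq j$ is the graph of an automorphism of $\mathfrak{sl}_2(F_\fl)$. So $\rho_i\cong\rho_j$ on an open subgroup. By Proposition \ref{model}(2) and Fact \ref{tate}, there is a non-zero $M$-linear homomorphism $\alpha_0:A_i\to A_j$ over a finite extension. By Step 2 it is an isogeny, and $d=\alpha_0^\dagger\alpha_0$ lies in $F$. It spreads out over a finite cover of an open subset $W$ of the closure of $z_U$. For some $\delta>0$, the constructible set $W$ has $\mu_m$-mass at least $\delta$ for all large $m$.

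Consider $M$-linear quasi-isogenies $\alpha$ from the $i$-th to the $j$-th abelian variety at $y_m$. The level structures give each a matrix $[\alpha]\in\GL_2(M_\fl)$, defined up to a unit scalar. Let $\mathcal H_m$ be the set of those $\alpha$ that are integral outside $\fl$ and satisfy
\[\alpha^\dagger\alpha=d,\qquad\det[\alpha]\in\det[\alpha_0]\,\cO_{M,\fl}^\times .\]
For $g\in H$, the abelian varieties at $y_mg$ are identified with those at $y_m$ by quasi-isogenies that preserve the polarizations and are isomorphisms outside $\fl$. Under this identification $\alpha$ has the matrix $g^{-1}[\alpha]g$. Let $\|\cdot\|$ be the maximum norm on $\Mat_2(M_\fl)$. Specializing $\alpha_0$, we find a constant $D_0$ such that
\begin{equation}\label{many}
\mathrm{vol}\{k\in U:\ \|(ka_m)^{-1}[\alpha]\,ka_m\|\leq D_0\text{ for some }\alpha\in\mathcal H_m\}\geq\delta .
\end{equation}

Fix an ideal $I_0\subset\cO$ with $\bn(I_0)\subset U$. For $k\in U$ and $\alpha\in\mathcal H_m$ put
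\[p_{k,\alpha}(b)=(k\bn(b)a_m)^{-1}[\alpha]\,k\bn(b)a_m\qquad(b\in I_0),\]
a polynomial map of degree at most $2$. By Lagrange interpolation there is a constant $c_1$ with the following two properties, for every such polynomial map $p$ and every ball $I$. The supremum of $\|p\|$ on the next larger ball is at most $c_1\sup_I\|p\|$. For $\vartheta>0$, the part of $I$ where $\|p\|\leq\vartheta\sup_I\|p\|$ has relative measure at most $c_1\vartheta^{1/2}$. Choose $D>D_0$ with $c_1(c_1D_0/D)^{1/2}<\delta/2$. We claim that
\begin{equation}\label{claim}
\text{for all large $m$ there are $k\in U$ and $\alpha\in\mathcal H_m$ with $\|p_{k,\alpha}\|\leq D$ on all of $I_0$.}
\end{equation}

Call $k\in U$ \emph{exceptional} if two elements $\alpha,\alpha'\in\mathcal H_m$ with $\alpha'\notin M\alpha$ both have matrices of norm at most $D$ at $y_mka_m$. Then a fixed multiple of $\alpha'^\dagger\alpha$ is an $M$-linear endomorphism of the $i$-th abelian variety at $y_mka_m$, of bounded size and not in $M$. The locus in $\cY_U^h$ where such an endomorphism exists is closed and independent of $m$. It has $\mu$-measure zero by Step 2. So the exceptional set has volume less than $\delta/2$ for large $m$. Note also that if $\alpha,\alpha'\in\mathcal H_m$ and $\alpha'\in M\alpha$, then the determinant condition forces the factor to be a unit at $\fl$, so that $\|p_{k,\alpha}\|=\|p_{k,\alpha'}\|$.

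Suppose that (\ref{claim}) fails for such an $m$, and fix $k$. Let $Y$ be the set of $b\in I_0$ such that $k\bn(b)$ is not exceptional and $\|p_{k,\alpha}(b)\|\leq D_0$ for some $\alpha\in\mathcal H_m$. To each such pair $(b,\alpha)$ attach the largest ball around $b$ on which $\|p_{k,\alpha}\|\leq D$. It is a proper sub-ball of $I_0$, so the supremum of $\|p_{k,\alpha}\|$ on it is at least $D/c_1$. The maximal balls so obtained are disjoint and cover $Y$. Let $I$ be one of them, attached to $\alpha$. Since the points of $Y$ are not exceptional, $\|p_{k,\alpha}\|\leq D_0$ on all of $Y\cap I$. Hence $Y\cap I$ has relative measure less than $\delta/2$ in $I$, and the same holds for $Y$ in $I_0$. We average over $k$ and add the exceptional set, and obtain a contradiction with (\ref{many}). This proves (\ref{claim}).

Take $k_m$ and $\alpha_m$ as in (\ref{claim}), and write $k_m^{-1}[\alpha_m]k_m=\sm{r_1}{r_2}{r_3}{r_4}$. The first row of $p_{k_m,\alpha_m}(b)$ is
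\[\bigl(r_1-r_3b,\ \ \varpi^{-2m}(r_2+(r_1-r_4)b-r_3b^2)\bigr).\]
So $r_2$, $r_1-r_4$ and $r_3$ tend to $0$, while $r_1$ stays bounded. Thus $[\alpha_m]$ is bounded, and its distance from the scalars tends to zero.

A fixed multiple of $\alpha_m$ is therefore a homomorphism of bounded size between the reductions of the two fixed abelian schemes at $x_i$ and $x_j$. The scheme of such homomorphisms is finite over $R$, and flat outside finitely many primes. So in both (A) and (B), infinitely many $\alpha_m$ come from a single $\alpha\in\cE^\times$. Its matrix $\underline t_j^{-1}\alpha\,\underline t_i$ must be scalar. By Lemma \ref{rational} this contradicts our hypothesis on $t_i$ and $t_j$.

\medskip
\emph{Step 4. Almost every $z$ is fixed by $H^h$.}
Let $\mathfrak n$ be the Lie algebra of the diagonal $N$. Since $\mathfrak n$ and $\mathfrak b^h$ are $F_\fl$-subspaces, Steps 1 and 3 give
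\[\fs(z)\supset[\mathfrak n,\fs(z)]=[\mathfrak n,\fs'(z)]=\mathfrak b^h,\qquad\fs(z)\supset[\mathfrak b^h,\fs(z)]=[\mathfrak b^h,\fs'(z)]=\mathfrak{sl}_2(F_\fl)^h .\]
So almost every $z$ has an open stabilizer and a countable orbit, and $\mu$ is atomic. The $N$-orbit of an atom is finite, and $N$ is divisible, so every atom is fixed by $N$.

The stabilizer of an atom thus meets each factor $H$ in an open subgroup normalized by $N$. That subgroup contains the commutators of $\bn(b)$ with $\diag(u,u^{-1})$ for $u$ near $1$, and these exhaust $N$. An open subgroup of $H$ containing $N$ is $H$ itself. This completes the proof of Theorem \ref{equi}.\qed

\subsection{Ideals generated by CM values}
Let $\Phi$ be a regular function on $P_{\Qb}$. After enlarging $E$ and multiplying $\Phi$ by an integer, we may regard it as a function on $\cP$. Its values at the points $x_ig$, $g\in H$, then lie in $\Rb$ and in an extension of $E$ unramified outside $\ell$. The Galois group permutes them, by Proposition \ref{model}(3). So they generate an ideal that descends to $R$.

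\begin{corollary}\label{gcd}
Suppose that $\bn(b)\Phi=\zeta\Phi$ for some $b\in F_\fl$ and some $\ell$-power root of unity $\zeta\neq1$. Let $J$ and $J_m$ be the $\Rb$-modules generated respectively by
\[\Phi(x_ig)\quad(1\leq i\leq h,\ g\in H)\qquad\text{and}\qquad\sum_{i=1}^h\Phi(x_ika_m)\quad(k\in U).\]
Then $J_m=J$ for all large $m$.
\end{corollary}
\begin{proof}
Since $\rho_0$ takes values in $U$, we may regard $J_m\subset J$ as ideals of $R$. Suppose that they differ for infinitely many $m$. Then $J\neq0$, and $J_m\subset\fp_mJ$ for some prime $\fp_m$. Choose $\fP_m$ above $\fp_m$. After passing to a subsequence, we are either in situation (A) with $\fp_m\nmid J$, or in situation (B). In (B) we first enlarge $E$ as required before Theorem \ref{equi}, and then put $e=\ord_\fp J+1$.

For a function $f$ on $\cP^h$, let $Z(f)\subset|\cY^h|$ be its zero locus in (A), and the Greenberg transform of its zero scheme in (B). This set is closed and constructible. Let $\Phi_i$ be the pull-back of $\Phi$ from the $i$-th factor. By assumption $Z(\sum_i\Phi_i)$ has full measure for every $\mu_m$, and hence for the limit $\mu$.

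By Theorem \ref{equi}, the same is true after we translate by $\bn(b)$ in the $i$-th factor alone. The two functions differ by $(\zeta-1)\Phi_i$, and $\zeta-1$ is a unit. So $Z(\Phi_i)$ has full measure. So does
\[Z=\bigcap_{i}\bigcap_{g\in H^h}Z(g\Phi_i),\]
in which only countably many distinct sets occur.

The set $Z$ is Zariski closed and $H^h$-stable. It is therefore the inverse image of a closed subset of $\cY_U^h$, and so it is constructible. Hence $\mu_m(Z)>0$ for large $m$, and $Z$ contains a translate of $y_m$. It then contains $y_m$. This says that $J\subset\fp_m$ in (A) and $J\subset\fp^e$ in (B), which is false.
\end{proof}

\section{Non-vanishing of L-values modulo all primes}

We first identify the limit of the greatest common divisors. For $w\in\mathcal K$, let $\fa(w)$ be the $\Rb$-module generated by the $\phi_w(t,g)$ with $t\in\cG$ and $g\in H$.

\begin{lemma}\label{ideal}
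There are $b_+,b_-\in\Qb^\times$ such that $\fa(g_nw_{u,s})=b_\epsilon\Rb$, with $\epsilon=\eta_\fl(\varpi^nu)$, for all $n$, all $u\in\cO^\times$ and all $s\geq s_0$.
\end{lemma}
\begin{proof}
By (\ref{move}), in the definition of $\fa(w)$ it is enough to let $t$ run through representatives of the finite group $\cG/M_\fl^\times$. By Proposition \ref{function} and the remark before Corollary \ref{gcd}, the module $\fa(w)$ comes from a fractional ideal of a number field. So it is principal.

Suppose that $\fa(w)=0$. By strong approximation, $\varphi_w$ then vanishes on $B^\times\A_M^\times B^1_\A$, where $B^1$ is the group of norm one. This set is the kernel of $\eta\circ\nu$. Hence $\varphi_w\cdot(\eta\circ\nu)=-\varphi_w$. Since $\pi\not\cong\pi\otimes\eta$, we get $w=0$.

If $\det g$ is a norm from $M_\fl$, then $Hg\subset M_\fl^\times H$, and (\ref{move}) gives $\fa(gw)=\fa(w)$. Now $g_nw_{u,s}$ is the characteristic function of $a(1+\fl^s)$, where $a=\varpi^{-n}u$. It is an $\Rb$-linear combination of $N$-translates of the characteristic function of $a(1+\fl^{s_0})$. Conversely, the latter is a sum of translates of the former by matrices $\diag(a',1)$ with $a'$ a norm. So $\fa(g_nw_{u,s})$ is independent of $s$, and depends on $a$ only modulo norms.
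\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $s\geq s_0$, since every packet contains packets with larger $s$. Fix $u$, let $n$ be large, and put $\epsilon=\eta_\fl(\varpi^nu)$. Let $\delta_1,\dots,\delta_h$ be finite ideles representing $\Delta$, and put
\[S_n(t)=\sum_{i=1}^h\phi_{w_{u,s}}(\delta_it,g_n).\]
We have
\[w_{u,s}=q^{-s}\sum_{a\in\fl^{-s}/\cO}\psi(-ua)\,\bn(a)w_0 .\]
By (\ref{unip}) and (\ref{uchi}), $S_n$ is therefore a function on the finite $\ell$-group $\Gamma/t(\fl^n)$. Its average against $\chi$ is $Q(\chi)$ for $\chi\in X(n,s,u)$, and zero for the other $\chi$. Fourier inversion on an $\ell$-group is defined over $\Rb$. So the $Q(\chi)$ with $\chi\in X(n,s,u)$ generate the same $\Rb$-module $\mathfrak q_n$ as the values $S_n(t)$. In particular $\mathfrak q_n\subset b_\epsilon\Rb$, by Lemma \ref{ideal}.

We prove the opposite inclusion for large $n$. Write $n=2m+\iota$ with $\iota\in\{0,1\}$, so that $g_n=\varpi^ma_mg_\iota$. Put $\Phi=\Phi_{g_\iota w_{u,s}}$. For a suitable $b$, the element $\bn(b)$ acts on $\Phi$ by a non-trivial $\ell$-power root of unity.

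Take $U$ small, depending only on $u$ and $s$. Then every $k\in U$ can be written as $t'k'$, with $t'\in M_\fl^\times$ and with $k'$ lower triangular and so close to $1$ that $g_n^{-1}k'g_n$ fixes $w_{u,s}$ for all $n\geq0$. By (\ref{move}),
\[\sum_{i=1}^h\Phi(x_{\delta_it}\,ka_m)=\omega_\fl(\varpi)^{-m}\lambda(t')^{-1}S_n(tt')\in\mathfrak q_n .\]
By Lemma \ref{torsion}, Corollary \ref{gcd} applies to the ideles $\delta_it$. It shows that, for large $n$, the module $\mathfrak q_n$ contains $\Phi(x_{\delta_it}g)$ for all $i$ and all $g\in H$. Let $t$ run through representatives of $\cG/M_\fl^\times$. We obtain
\begin{equation}\label{stable}
\mathfrak q_n=\fa(g_\iota w_{u,s})=b_\epsilon\Rb
\end{equation}
for all large $n$. Only finitely many $u$ and $\iota$ occur, so the bound on $n$ may be taken to depend on $s$ alone.

Now put $\Omega_\pm=b_\pm^2/c_0$. By Proposition \ref{wald},
\begin{equation}\label{square}
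\Lalg(\chi)\in\bigl(Q(\chi)/b_{\epsilon(\chi)}\bigr)^2\,\Rb^\times .
\end{equation}
So (\ref{stable}) with $s=s_0$ gives the integrality of $\Lalg(\chi)$ for $n\geq n_0$. For general $s$ it gives the last assertion of the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{degone}]
Fix $E$ as in Proposition \ref{model}, so large that $\Phi_{w_0}$ and $\Phi_{g_1w_0}$ are defined over it. For $\sigma\in\Gal(\Qb/E)$, Proposition \ref{model}(3) and (\ref{move}) show that $\sigma\phi_{w_0}(t,g_n)$ is $\phi_{w_0}(t\rho_0(\sigma),g_n)$ times a unit independent of $t$. Hence
\begin{equation}\label{galois}
\sigma Q(\chi)\in Q(\chi^\sigma)\,\Rb^\times .
\end{equation}

Put $f=[E:\Q]!$ and $s=\max(s_0,\,r+\ord_\ell f)$. Let $\fP$ be a prime of $\Rb$ above a prime $p$ with $e(p)\leq r$. The image of its decomposition group in $\Gal(\Qb/E)$ under the $\ell$-adic cyclotomic character contains $p^f$. So it contains $1+\ell^s\Z_\ell$.

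Since $\Gamma\cong\Z_\ell$, the $s$-packet of a character $\chi$ of large conductor is $\{\chi^a:a\in1+\ell^s\Z_\ell\}$. By (\ref{galois}) and (\ref{square}), the values of $\Lalg$ on this packet all have the same valuation at $\fP$. By Theorem \ref{main} that valuation is zero as soon as $n$ exceeds a bound depending only on $s$. This proves the first assertion, and (1) is a special case of it.

For (2), fix $r$. Only finitely many characters have conductor $\fl^n$ with $n<n(r)$. So only finitely many primes with $e(p)\leq r$ fail to be prime to some non-zero $\Lalg(\chi)$. The primes with $e(p)>r$ have density $O(\ell^{-r})$, by Dirichlet's theorem. Letting $r\to\infty$ completes the proof.
\end{proof}

\end{document}
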